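\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hc}{\mathcal H}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Wc}{\mathcal W}
\newcommand{\hf}{\mathfrak h}
\newcommand{\Hf}{H^{\mathrm f}}
\newcommand{\dG}{\mathrm d\Gamma}
\newcommand{\one}{\mathbf 1}
\newcommand{\Ob}{\Omega_\beta}
\newcommand{\e}{\varepsilon}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Quantum Brownian motion at arbitrary coupling]{Quantum Brownian motion in a thermal\\ radiation field at arbitrary coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
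We consider a quantum particle on $\Z^3$ coupled to a free massless Bose field on $\R^3$ at positive temperature, either linearly to a scalar field or minimally to the electromagnetic field. The particle is assumed to be slower than the field by a fixed numerical factor. For every non-zero coupling, every temperature and every normal initial state, we prove that its rescaled position converges to a non-degenerate Brownian motion. In equilibrium, its velocity autocorrelation decays exponentially. Earlier derivations of diffusion in a propagating field required a small coupling, a correspondingly large mass, and an internal degree of freedom. The proof rests on a Mourre estimate for the fully coupled Liouvillean. Following an idea of Duerinckx and Shirley, the conjugate operator is built from the extremal bosons rather than by second quantization.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
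\tableofcontents

\section{Introduction and main results}

\subsection{General overview}
A particle moving through a field in thermal equilibrium should forget its initial velocity and perform a Brownian motion on large scales. It is an old problem of non-equilibrium statistical mechanics to deduce this from a translation-invariant Hamiltonian, with no randomness other than the thermal state of the field. For a quantum particle with a local coupling to a free Bose field, the results that we know of are all perturbative in the coupling constant $\lambda$.
\begin{enumerate}[---]
\item In the kinetic limit $\lambda\to0$, on times of order $\lambda^{-2}$, Erd\H os~\cite{Er} derived a linear Boltzmann equation.
\item At fixed small $\lambda$, De Roeck, Fr\"ohlich and Pizzo~\cite{DFP} proved diffusion when each lattice site carries its own independent reservoir; see also~\cite{DFS}.
\item For a single propagating field, diffusion was proved by De Roeck and Fr\"ohlich~\cite{DF} in dimension $d\ge4$, and by De Roeck and Kupiainen~\cite{DK} for $d\ge3$. These are the closest earlier results. In both, $\lambda$ is small, the hopping amplitude is of order $\lambda^2$, and the particle has an internal degree of freedom that allows it to exchange single bosons with the field.
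\end{enumerate}
Static random potentials pose a different problem; see~\cite{Fu,OA} for recent progress at weak disorder.

We treat a massless field in three dimensions, with arbitrary $\lambda\ne0$, a hopping amplitude independent of $\lambda$, and no internal degree of freedom. Two difficulties have to be overcome.
\begin{enumerate}[---]
\item The usual conjugate operator at positive temperature is the second quantization of the generator of frequency shifts~\cite{JP,Me}. To respect translation invariance, it must be centered at the particle. One jump then displaces all bosons at once, so the commutator is as large as the number operator, and complex deformations of the hopping term are exponentially unbounded.
\item A slow structureless particle can neither emit nor absorb a single boson. Fermi's golden rule gives no friction at order $\lambda^2$, and at large coupling there is no expansion to continue.
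\end{enumerate}

For the first point we use the main idea of Duerinckx and Shirley~\cite{DS}, which goes back to their work~\cite{DS21}: replace the \emph{sum} of the boson coordinates by their \emph{signed maximum}. The maximum is still covariant under translations, but it moves by at most one unit in a jump, however many bosons there are. In~\cite{DS}, this gives regular Mourre estimates for uncoupled Hamiltonians at zero temperature, and hence the instability of the mass shell at weak coupling. Positive temperature and diffusion are not considered there. We apply the idea to the retarded times of Lax and Phillips~\cite{LP}, and find that the commutator is positive at any coupling as soon as one boson is far enough from the particle.

For the second point, we must study approximate eigenvectors from which no boson escapes. We test them with two counter-propagating waves of high frequency. Their Thomson scattering measures the hopping operator at a single site, and this forces the vector to be close to equilibrium. The use of products of waves is reminiscent of Calder\'on's argument~\cite{Ca}.

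\subsection{Description of the models}

\subsubsection{The thermal field}
Fix an inverse temperature $\beta\in(0,\infty)$. We use the Araki--Woods representation~\cite{AW} in the form of Jak\v si\'c and Pillet~\cite{JP}. The single-boson space is $\hf=L^2(\R\times S^2,d\omega\,d\theta)$, and a boson has energy $\omega$ and momentum $\omega\theta$. Elements of $\hf$ are scalar for the scalar field, and take values in the complexified plane $\theta^\perp$ for photons. On the Fock space $\Gamma_s(\hf)$, with vacuum $\Omega$, we set
\[\Hf=\dG(\omega),\qquad \Phi(f)=a^*(f)+a(f),\qquad W(f)=e^{i\Phi(f)},\qquad \tilde f=e^{-\beta\omega/2}f.\]
The field algebra $\Wc$ is the von Neumann algebra generated by the $W(f)$ with $\overline{f(-\omega,\theta)}=\tilde f(\omega,\theta)$. The corresponding $W(\tilde f)$ generate the commutant $\Wc'$. The vector $\Omega$ represents the Planck state. It is cyclic and separating for $\Wc$, with modular operator $e^{-\beta\Hf}$.

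The form factor $\rho$ is even, real on $\R$, and non-zero on $\R\setminus\{0\}$. We assume that it is analytic in a strip around $\R$, where it decays faster than any power. A Gaussian is an example. We put
\[G(\omega)=\Big(\frac{\omega}{1-e^{-\beta\omega}}\Big)^{1/2}\rho(\omega),\qquad G_x(\omega,\theta)=e^{-i\omega\theta\cdot x}G(\omega).\]
This is the thermal version of the usual coupling function $|k|^{-1/2}\rho(|k|)e^{-ik\cdot x}$.

\subsubsection{The coupled systems}
The state space is $\Hc=\ell^2(\Z^3)\otimes\Gamma_s(\hf)$, and the algebra of observables is $\Mc=B(\ell^2(\Z^3))\,\bar\otimes\,\Wc$. We write $X$ for the position of the particle, $e$ for the six unit vectors of $\Z^3$, and $x\sim x'$ for ordered pairs of neighbors.
\begin{enumerate}[---]
\item The \emph{lattice Nelson model} is generated by
\[H^{\mathrm N}=\Hf-J\sum_{x\sim x'}|x\rangle\langle x'|+\lambda\Phi(G_X).\]
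\item The \emph{tight-binding electron in black-body radiation} is generated by
\begin{equation}\label{eq:H}
H=\Hf+V,\qquad V=-J\sum_{x\sim x'}|x\rangle\langle x'|\otimes W(\eta_{xx'}),
\end{equation}
with Peierls phases $\eta_{x+e,x}=\lambda e^\perp\int_0^1G_{x+re}\,dr$, where $e^\perp=e-(\theta\cdot e)\theta$.
\end{enumerate}
As checked in Section~\ref{sec:liouv}, a unitary dressing that commutes with $X$ brings the Nelson model to the form~\eqref{eq:H}. We therefore work with~\eqref{eq:H}, where
\begin{equation}\label{eq:eta}
\eta_{x+e,x}=\lambda\,q_e(\theta)\,\frac{G_{x+e}-G_x}{i\omega},\qquad q_e=1\ \text{(scalar field)},\qquad q_e=-\frac{e^\perp}{\theta\cdot e}\ \text{(photons)}.
\end{equation}
We write $\tau_t(O)=e^{itH}Oe^{-itH}$ and $X(t)=\tau_t(X)$. The lattice spacing and the speed of the field are equal to $1$, and we assume throughout that
\begin{equation}\label{eq:ass}
\lambda\in\R\setminus\{0\},\qquad 0<J\le\tfrac1{24}.
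\end{equation}

\subsection{Translation invariance}
Let $U_y$, $y\in\Z^3$, be the joint translation of particle and field, $U_y(\delta_x\otimes\varphi)=\delta_{x+y}\otimes\Gamma(e^{-i\omega\theta\cdot y})\varphi$. The observables of momentum $p\in\R^3$ form the space
\[\Mc_p=\{O\in\Mc:\ OU_y=e^{ip\cdot y}U_yO\ \text{for all }y\}.\]
Thus $e^{ip\cdot X}\in\Mc_p$, and $\Mc_0$ is the algebra of translation-invariant observables. The fiber Liouvilleans are the self-adjoint operators
\begin{equation}\label{eq:L}
L(p)=H-\tilde V_p,\qquad \tilde V_p=-J\sum_e e^{ip\cdot e}\,W(\tilde\eta_{e0})U_e,\qquad L:=L(0).
\end{equation}
The following lemma is a consequence of standard modular theory.

\begin{lem}[Equilibrium state]\label{lem:kms}
There is a unit vector $\Ob\in\Hc$ that is cyclic and separating for $\Mc_0$ and defines a $\beta$-KMS state of $(\Mc_0,\tau_t)$. It satisfies $L\Ob=0$, $e^{c|X|}\Ob\in\Hc$ for all $c$, and
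\begin{equation}\label{eq:rep}
\tau_t(O)\Ob=e^{itL(p)}O\Ob\qquad\text{for all }O\in\Mc_p.
\end{equation}
\end{lem}

\subsection{Main results}
The first result is a Mourre estimate for the coupled Liouvillean, uniform over the real line.

\begin{theor}[Mourre estimate]\label{th:mourre}
For both models, under~\eqref{eq:ass}, there are a self-adjoint operator $A$ commuting with $X$ and a constant $\e>0$ with the following properties.
\begin{enumerate}[(i)]
\item The map $(\alpha,p)\mapsto e^{\alpha A}L(p)e^{-\alpha A}-\Hf$ extends from $i\R\times\R^3$ to an analytic family of bounded operators on $\{|\Re\alpha|<\frac14\}\times\mathbb C^3$. Moreover $e^{|A|/2}\Ob\in\Hc$.
\item The only eigenvectors of $L$ are the multiples of $\Ob$. For $p\in\R^3\setminus2\pi\Z^3$, the operator $L(p)$ has no eigenvalue.
\item For all $E\in\R$ and all unit vectors $\psi\in D(L)$,
\[\|(L-E)\psi\|+|\langle\Ob,\psi\rangle|\le\e\quad\Longrightarrow\quad\langle\psi,[L,iA]\psi\rangle\ge\e.\]
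\end{enumerate}
\end{theor}

Its dynamical consequences are our main goal. Let $v=i[H,X_1]\in\Mc_0$ be the first component of the velocity, and let $\mathcal C(t)=\langle\Ob,\tau_t(v)v\,\Ob\rangle$.

\begin{cor}[Quantum Brownian motion]\label{cor:main}
For both models, under~\eqref{eq:ass}, the following hold at every $\beta\in(0,\infty)$.
\begin{enumerate}[(i)]
\item \emph{Return to equilibrium:} for all $B\in\Mc_0$, we have $\tau_t(B)\to\langle\Ob,B\Ob\rangle$ in the weak operator topology as $t\uparrow\infty$.
\item \emph{Green--Kubo formula:} $|\mathcal C(t)|\le Ce^{-c|t|}$ for some $c>0$, and for $t\ge0$,
\[\|X(t)\Ob\|^2=6Dt+O(1),\qquad D:=\int_0^\infty\Re\,\mathcal C(t)\,dt\ \in(0,\infty).\]
\item \emph{Brownian limit:} let $(\mathsf B_t)$ be a Brownian motion in $\R^3$ with covariance $2Dt\operatorname{Id}$. For all $0\le t_1\le\dots\le t_m$ and $p_1,\dots,p_m\in\R^3$, in the weak operator topology,
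\[\lim_{\epsilon\downarrow0}\ e^{i\epsilon p_1\cdot X(t_1/\epsilon^2)}\cdots e^{i\epsilon p_m\cdot X(t_m/\epsilon^2)}=\mathbb E\exp\Big(i\sum_jp_j\cdot\mathsf B_{t_j}\Big).\]
\end{enumerate}
In particular, in every normal initial state, the law of $X(t)/\sqrt t$ converges to the centered Gaussian law with covariance $2D\operatorname{Id}$. This includes the product of any particle state with the Planck state.
\end{cor}

We mention some limitations. A bound on $J$ is essential to the method, since the bosons must outrun the particle. The value $\frac1{24}$ is not optimal: we expect the result for all $J<1/(2\sqrt3)$, that is, whenever the free particle is slower than the field. We use the linear dispersion relation and the analyticity of $\rho$, so we do not recover all the fields allowed in~\cite{DF,DK}. Finally, one step is a compactness argument, and we get no explicit bound on $D$ or $c$.

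\section{Conjugate operator and Mourre estimate}

\subsection{The fiber Liouvilleans}\label{sec:liouv}
We first reduce the Nelson model to~\eqref{eq:H} by a Lang--Firsov transformation~\cite{LF}. The function $G_x-\tilde G$ vanishes at $\omega=0$, so $h_x:=\lambda(G_x-\tilde G)/(i\omega)$ belongs to $\hf$. The scalar products $\langle h_x,h_{x'}\rangle$ are real, because the angular average of $e^{i\omega\theta\cdot x}$ is real. Also $\langle h_x,\omega h_x\rangle=0$, since the integrand is odd in $\omega$. Recall that
\begin{equation}\label{eq:weyl}
W(h)^*\dG(n)W(h)=\dG(n)+\Phi(inh)+\langle h,nh\rangle.
\end{equation}
Hence $\mathcal U=W(h_X)$ satisfies $\mathcal U(H^{\mathrm N}-\lambda\Phi(\tilde G))\,\mathcal U^*=H$, with $\eta_{xx'}=h_x-h_{x'}$.

Subtracting $\lambda\Phi(\tilde G)$ does not change the dynamics of $\Mc$, since this operator and its free evolution are affiliated with $\Wc'$. We have $\mathcal U=W(h_X-h_0)W(h_0)$, where the first factor is in $\Mc$ and the second conjugates each Weyl operator to a multiple of itself. Moreover $\mathcal U^*U_y\,\mathcal UU_y^*\in\Wc'$. So conjugation by $\mathcal U$ preserves $\Mc$ and each $\Mc_p$.

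\begin{proof}[Proof of Lemma~\ref{lem:kms}]
The algebra $\Mc_0$ is the crossed product of $\Wc$ by the lattice translations. The vector $\Omega_0=\delta_0\otimes\Omega$ is cyclic and separating for it, with modular operator $e^{-\beta\Hf}$, and $\Mc_0'$ is generated by $\Wc'$ and the $U_y$; see~\cite[Section~X.1]{Ta}. Let $\mathcal J$ be the modular conjugation. The operators $\mathcal JV\mathcal J$ and $\tilde V_0$ belong to $\Mc_0'$, and both map $\Omega_0$ to $e^{-\beta\Hf/2}V\Omega_0$. They are therefore equal.

Theorem~\ref{th:araki} now provides $\Ob$. The $n$-th term of its Dyson series is supported in $\{|X|\le n\}$, which gives the decay in $X$. For $O\in\Mc_p$ we have $\tilde V_p\tau_t(O)=\tau_t(O)\tilde V_0$, so Trotter's formula yields $e^{itL(p)}Oe^{-itL}=\tau_t(O)$. This proves~\eqref{eq:rep}.
\end{proof}

\subsection{Construction of conjugate operator}

\subsubsection{Motivation}
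From now on we also use the variable $s\in\R$ dual to $\omega$, so that $\omega=-i\partial_s$. Under the free evolution, $s$ increases at unit speed, and a translation by $y$ shifts it by $\theta\cdot y$. The function $\eta_{x+e,x}$ is concentrated near $s=\theta\cdot x$. More precisely, by analyticity of $\rho$ we can fix $\kappa\in(0,\frac1{10}]$ such that
\[e^{\kappa|s|}\eta_{e0},\quad e^{\kappa|s|}\tilde\eta_{e0},\quad e^{\kappa|s|}\partial_s\eta_{e0}\ \in\hf.\]

The Liouvillean contains two copies of the particle. One is at $X$. The other, carried by $\tilde V_p$, is at a point $Y$, which equals $0$ in the representation~\eqref{eq:L}. A boson is outgoing if $s$ is larger than both $\theta\cdot X$ and $\theta\cdot Y$, and incoming if it is smaller than both. In the spirit of~\cite{DS}, we want $A$ to be the distance of the furthest outgoing boson minus that of the furthest incoming boson. We regularize each maximum as the logarithm of a sum of exponentials.

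\subsubsection{Definition and regularity}
Set
\[n_\pm=\exp\Big(\kappa\big(\pm s-\max(\pm\theta\cdot X,\pm\theta\cdot Y)\big)\Big),\qquad N_\pm=\dG(n_\pm),\qquad\Nc=1+N_++N_-.\]
Note that
\begin{equation}\label{eq:n}
n_\pm\le e^{\kappa|s-\theta\cdot X|},\qquad n_++n_-\ge e^{-\kappa|s-\theta\cdot X|},
\end{equation}
and likewise with $Y$ instead of $X$. For $\delta\in(0,1]$, define the multiplication operators
\[M_\pm=\log(1+\delta N_\pm),\qquad A_\delta=M_+-M_-,\qquad \xi_\pm=\frac{\delta N_\pm}{1+\delta N_\pm},\qquad\Xi_\delta=\xi_++\xi_-.\]

\begin{lem}\label{lem:A}
There is $C<\infty$ such that the following hold for all $\delta\in(0,1]$ and $p\in\R^3$.
\begin{enumerate}[(i)]
\item The analyticity statement of Theorem~\ref{th:mourre}(i) holds for $A=A_\delta$.
\item $[L(p),iA_\delta]\ge\frac\kappa5\,\Xi_\delta-C\delta$.
\item $\|\Nc^{1/2}e^{itL(p)}\Nc^{-1/2}\|\le e^{C|t|}$, and all eigenvectors of $L(p)$ belong to $D(\Nc^{1/2})$.
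\end{enumerate}
\end{lem}

\begin{proof}
The operator $L(p)-\Hf$ is a combination, with coefficients of modulus $J$, of the twelve unitaries $\sum_x|x+e\rangle\langle x|\otimes W(\eta_{x+e,x})$ and $W(\tilde\eta_{e0})U_e$. This family is closed under adjoints. Let $S$ be one of its members.

\step1 Regularity.\\
The shift contained in $S$ changes $n_\pm$ by a factor at most $e^\kappa$. For the Weyl operator we use~\eqref{eq:weyl}, the first bound in~\eqref{eq:n}, and
\[\Phi(in\eta)\le\epsilon\,\dG(n)+\epsilon^{-1}\langle\eta,n\eta\rangle.\]
With $\gamma:=\frac54\kappa>e^\kappa-1$, this gives
\begin{equation}\label{eq:SNS}
S^*N_\pm S\le(1+\gamma)N_\pm+C.
\end{equation}
Thus $e^{aM_++bM_-}Se^{-aM_+-bM_-}$ is bounded for $(a,b)=(\pm\frac12,0)$ and $(0,\pm\frac12)$. By the three lines theorem, it is bounded on their convex hull. Since $e^{\alpha A_\delta}\Hf e^{-\alpha A_\delta}=\Hf+i\alpha\kappa\,\Xi_\delta$, item~(i) follows. The bound in~(iii) follows from~\eqref{eq:SNS} and $e^{-it\Hf}\Nc e^{it\Hf}\le e^{\kappa|t|}\Nc$, by the Dyson series.

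\step2 Positivity.\\
We drop the index $\pm$. The functions $\log(1+r)$ and $r/(1+r)$ are operator monotone and concave, so~\eqref{eq:SNS} implies
\[S^*MS\le M+\gamma\xi+C\delta,\qquad S^*\xi S\le(1+\gamma)\xi+C\delta.\]
The same bounds hold with $S^*$ instead of $S$. Hence
\[\pm(S^*MS-M)\le Q:=\gamma(1+\gamma)\xi+C\delta.\]
As $[M,S]=S(S^*MS-M)$, we obtain
\[|\langle\psi,[M,S]\psi\rangle|\le\|Q^{1/2}S^*\psi\|\,\|Q^{1/2}\psi\|\le\big\langle\psi,\big(\gamma(1+\gamma)^2\xi+C\delta\big)\psi\big\rangle.\]
Now $\gamma(1+\gamma)^2\le\frac85\kappa$ and $12J\le\frac12$, while $[\Hf,iA_\delta]=\kappa\,\Xi_\delta$. This proves~(ii).

For an eigenvector $\psi$, the virial theorem and~(ii) give $\langle\psi,\Xi_\delta\psi\rangle\le C\delta\|\psi\|^2$. Dividing by $\delta$ and letting $\delta\downarrow0$ completes the proof of~(iii).
\end{proof}

The coupling enters Lemma~\ref{lem:A}(ii) only through the error $C\delta$. So the Mourre estimate can only fail on vectors for which $\Nc$ stays bounded. We call a sequence $(\psi_n)$ \emph{confined at momentum $p$} if there are $E_n\in\R$ such that
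\[\sup_n\|\Nc^{1/2}\psi_n\|<\infty,\qquad\big(e^{-itL(p)}-e^{-itE_n}\big)\psi_n\to0\quad\text{for all }t\in\R.\]
By Lemma~\ref{lem:A}(iii), a constant sequence equal to an eigenvector is confined.

\subsection{Thomson scattering}
We derive a local identity for confined sequences. To state it, we restore the coordinate $Y$.

Let $\hat\Hc=\ell^2(\Z^3)\otimes\Hc$, where $Y$ is the position in the new factor. For an oriented bond $b=(x,x')$, write $|b|=|x|$. Let $S_b=|x\rangle\langle x'|\otimes W(\eta_b)$ act on the coordinate $X$, and let $\tilde S_b=|x'\rangle\langle x|\otimes W(\tilde\eta_b)$ act on $Y$. Define
\[\hat L=\Hf-J\sum_b(S_b-\tilde S_b),\qquad B(t)=e^{it\hat L}Be^{-it\hat L}.\]
The $\tilde S_b$ commute with $\Mc$, and $B(t)=\tau_t(B)$ for $B\in\Mc$.

If $\varphi$ is a $1$-Lipschitz function of $X$ alone or of $Y$ alone, the anti-Hermitian part of $e^{\varphi}\hat Le^{-\varphi}$ has norm at most $6J\sinh1<0.3$. Therefore
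\begin{equation}\label{eq:LR}
\|e^{\varphi}e^{it\hat L}e^{-\varphi}\|\le e^{0.3|t|}.
\end{equation}

The \emph{lift} of $\psi\in\Hc$ at momentum $p$ is the function $\Psi(y)=e^{ip\cdot y}U_y\psi$. It is not in $\hat\Hc$, but $\|\one_{X=x}\Psi\|=\|\one_{Y=y}\Psi\|=\|\psi\|$ for all $x,y$. In particular,
\begin{equation}\label{eq:pair}
|\langle\zeta,\Psi\rangle|\le C\|\langle X\rangle^2\zeta\|\,\|\psi\|.
\end{equation}
By~\eqref{eq:LR}, the group $e^{it\hat L}$ acts on lifts. It maps the lift of $\psi$ to that of $e^{itL(p)}\psi$. Lifting also commutes with $N_\pm$.

Let $\Sigma\subset S^2$ be a cap of angular radius $\pi/4$. Choose a smooth real function $\phi$, scalar or tangent according to the model, supported in $\Sigma\cap\{\theta_1\theta_2\theta_3\ne0\}$, such that
\[c_e:=\int_{S^2}\phi\cdot q_e\ne0\qquad\text{for all }e.\]
For photons, concentrate $\phi$ near one point, with a polarization that has no zero coordinate. As $c_e=c_{-e}$, we may write $c_b$ for a bond of direction $e$. Summing over the twelve oriented bonds that contain the origin, we set
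\[K=\sum_{b\ni0}c_b^2S_b,\qquad\tilde K=\sum_{b\ni0}c_b^2\tilde S_b.\]
Finally, given $\hat u\in C^\infty_c(\R)$, we put $u(t)=\int e^{i\omega t}\hat u\,d\omega$ and $\tilde u(t)=\int e^{i\omega t-\beta\omega/2}\hat u\,d\omega$.

\begin{lem}\label{lem:thomson}
Let $(\Psi_n)$ be the lifts of a confined sequence. Let $\chi_n\in\hat\Hc$ be vectors with finitely many bosons, with $\|\Nc\chi_n\|\le C$, and supported in $\{|X|\le C\}$. Assume that either
\begin{enumerate}[(a)]
\item $|Y|\le C$ on the support of $\chi_n$; or
\item $|Y|\ge r_n\to\infty$ and $\sup_{\theta\in\Sigma}\theta\cdot Y\le0$ on the support of $\chi_n$.
\end{enumerate}
Then, for all $\hat u\in C_c^\infty(\R)$,
\begin{equation}\label{eq:thomson}
\int_\R\big\langle\chi_n,\big(u(t)^2K(t)-\tilde u(t)^2\tilde K(t)\big)\Psi_n\big\rangle\,dt\ \to\ 0.
\end{equation}
In case~(b), the term with $\tilde K$ tends to $0$ by itself.
\end{lem}

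\begin{proof}
The last claim follows from~\eqref{eq:LR} and dominated convergence. To prove~\eqref{eq:thomson}, we are free to pass to subsequences. In pairings with $\Psi_n$, unbounded operators are understood to act on $\chi_n$ by their adjoints. We split the proof into four steps.

\step1 Commutator of the incoming and outgoing fields.\\
For $f\in\hf$, define
\[f^t=e^{-it\omega}f,\qquad a_t(f)=e^{it\hat L}a(f^t)e^{-it\hat L},\qquad f_b(t)=\langle f^t,\eta_b\rangle,\qquad\tilde f_b(t)=\langle f^t,\tilde\eta_b\rangle.\]
From $[a(f),W(\eta)]=i\langle f,\eta\rangle W(\eta)$, we get
\begin{equation}\label{eq:I}
\partial_ta_t(f)=I_f(t):=-J\sum_b\big(f_b(t)S_b(t)-\tilde f_b(t)\tilde S_b(t)\big),
\end{equation}
which is a bounded operator. We have $[a_T(f),a_{-T}(g)]=\int_{-T}^T[I_f(t),a_{-T}(g)]dt$. Inserting $a_{-T}(g)=a_t(g)-\int_{-T}^tI_g$, and using $[S_b(t),\tilde S_{b'}(t')]=0$, we find
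\begin{multline}\label{eq:comm}
[a_T(f),a_{-T}(g)]=iJ\sum_b\int_{-T}^T\big(f_bg_bS_b-\tilde f_b\tilde g_b\tilde S_b\big)(t)\,dt\\
-J^2\sum_{b,b'}\iint_{-T<t'<t<T}\Big(f_b(t)g_{b'}(t')[S_b(t),S_{b'}(t')]+\tilde f_b(t)\tilde g_{b'}(t')[\tilde S_b(t),\tilde S_{b'}(t')]\Big)dt\,dt'.
\end{multline}

\step2 Proof that, if $f,g$ have compact support in $s$ and are supported in $\theta\in\Sigma$ and $\theta\in-\Sigma$ respectively, then for $T\ge1$,
\begin{equation}\label{eq:vanish}
\limsup_n\big|\langle\chi_n,[a_T(f),a_{-T}(g)]\Psi_n\rangle\big|\le CT^3e^{-\kappa T/20}.
\end{equation}
We treat the product $a_{-T}(g)a_T(f)$. The other one is symmetric, with $N_-$ in place of $N_+$. With $\zeta_n=e^{-iT\hat L}a_{-T}(g)^*\chi_n$, the quantity to bound is
\[\langle a^*(f^T)\zeta_n,\,e^{-iT\hat L}\Psi_n\rangle.\]
By~\eqref{eq:n} and the bound on $\Nc\chi_n$, the vectors $a^*(f)\chi_n$, $a^*(g)\chi_n$ and $a^*(f)a^*(g)\chi_n$ are bounded in $n$. By~\eqref{eq:I} and~\eqref{eq:LR}, the operators $a_T(f)-a(f)$ and $a_{-T}(g)-a(g)$ are bounded on the spaces with weight $e^{\pm|X|}$. The computation of Step~1 shows the same for $[a(f),a_{-T}(g)]$. Since $a^*(f^T)\zeta_n=e^{-iT\hat L}a_T(f)^*a_{-T}(g)^*\chi_n$, we deduce
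\[\sup_n\|\langle X\rangle^2a^*(f^T)\zeta_n\|<\infty\qquad\text{for fixed }T.\]
By~\eqref{eq:pair}, we may then replace $e^{-iT\hat L}\Psi_n$ by $e^{-iTE_n}\Psi_n$, with an error that vanishes as $n\uparrow\infty$.

Let $m=\max(|X|,\sup_{\theta\in\Sigma}\theta\cdot Y)$. On the support of $f^T$ we have $n_+\ge ce^{\kappa(T-m)}$. The standard bound $\|a(h)\psi\|\le\|n_+^{-1/2}h\|\|N_+^{1/2}\psi\|$, applied at each value of $(X,Y)$, yields
\[|\langle\zeta_n,a(f^T)\Psi_n\rangle|\le Ce^{-\kappa T/2}\|\langle X\rangle^2e^{\kappa m/2}\zeta_n\|.\]
In both cases (a) and (b), $m$ is bounded on the support of $\chi_n$. By~\eqref{eq:I}, each term of $\zeta_n$ involves propagators of total duration at most $3T$. Applying~\eqref{eq:LR} with $\varphi=|X|$, with $\varphi=\sup_{\theta\in\Sigma}\theta\cdot Y$ and with $\varphi=0$, we get $\|e^{(m-0.9T)_+}\zeta_n\|\le CT$. The claim~\eqref{eq:vanish} follows.

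\step3 Passage to the limit.\\
Along a subsequence, the functions $\langle\chi_n,S_b(t)\Psi_n\rangle$ and $\langle\chi_n,[S_b(t),S_{b'}(t')]\Psi_n\rangle$ converge weakly-$*$ in $L^\infty$, for all $b,b'$. Call the limits $k_b(t)$ and $k_{bb'}(t,t')$. Moving the propagators onto $\chi_n$ and using~\eqref{eq:LR}, we find that these functions and their limits satisfy
\begin{equation}\label{eq:k}
|k_b(t)|\le Ce^{-(|b|-0.3|t|)_+},\qquad|k_{bb'}(t,t')|\le Ce^{-(\max(|b|,|b'|)-0.9\max(|t|,|t'|))_+}.
\end{equation}
In case~(a), we define $\tilde k_b$ and $\tilde k_{bb'}$ in the same way from the $\tilde S_b$, and they obey the same bounds. In case~(b), we set them equal to $0$. Indeed, $\tilde\eta_b\rightharpoonup0$ as $|b|\uparrow\infty$, so by~\eqref{eq:LR} and~\eqref{eq:pair} the terms with tildes in~\eqref{eq:comm} then contribute $o(1)$ at fixed $T$.

As $|t-\theta\cdot x|\ge(|t|-|x|)_+$, we also have
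\begin{equation}\label{eq:fb}
|f_b(t)|+|\tilde f_b(t)|\le C\|\langle s\rangle^9f\|\,\langle(|t|-|b|)_+\rangle^{-9}.
\end{equation}
The bounds~\eqref{eq:k} and~\eqref{eq:fb} make all sums and integrals below absolutely convergent. Letting $n\uparrow\infty$ and then $T\uparrow\infty$ in~\eqref{eq:comm} and~\eqref{eq:vanish}, we obtain
\begin{equation}\label{eq:limit}
i\sum_b\int\big(f_bg_bk_b-\tilde f_b\tilde g_b\tilde k_b\big)=J\sum_{b,b'}\iint_{t'<t}\Big(f_b(t)g_{b'}(t')k_{bb'}+\tilde f_b(t)\tilde g_{b'}(t')\tilde k_{bb'}\Big).
\end{equation}
By~\eqref{eq:fb} and density, this remains true if $f,g$ are only rapidly decaying in $s$.

\step4 High frequencies.\\
For large $\nu$, we choose $f,g$ by
\[\bar f=\frac{i\omega}{\lambda G}\,\hat u(\omega-\nu)\,\phi(\theta),\qquad\bar g=\pm\frac{i\omega}{\lambda G}\,\hat u(\omega+\nu)\,\phi(-\theta),\]
where the sign is the parity of $q_e$. This is where $\lambda\ne0$ and $\rho\ne0$ are used. For $b=(x+e,x)$, formula~\eqref{eq:eta} gives
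\[e^{-i\nu t}f_b(t)=\int_{S^2}(\phi\cdot q_e)\Big(e^{-i\nu\theta\cdot(x+e)}u\big(t-\theta\cdot(x+e)\big)-e^{-i\nu\theta\cdot x}u(t-\theta\cdot x)\Big)d\theta.\]
This is bounded by $C\langle(|t|-|b|)_+\rangle^{-9}$, uniformly in $\nu$. By the Riemann--Lebesgue lemma, it converges to $c_eu(t)(\one_{x+e=0}-\one_{x=0})$ as $\nu\uparrow\infty$.

The function $e^{i\nu t}g_b(t)$ has the same bound and the same limit. So do $e^{\beta\nu/2-i\nu t}\tilde f_b$ and $e^{-\beta\nu/2+i\nu t}\tilde g_b$, with $\tilde u$ instead of $u$. The factors $e^{\pm\beta\nu/2}$ cancel in~\eqref{eq:limit}. The right-hand side of~\eqref{eq:limit} contains the phase $e^{i\nu(t-t')}$, so it tends to $0$ by dominated convergence and the Riemann--Lebesgue lemma. The left-hand side tends to $i\sum_{b\ni0}c_b^2\int(u^2k_b-\tilde u^2\tilde k_b)$, which must therefore vanish. This is~\eqref{eq:thomson}.
\end{proof}

\subsection{Absence of other eigenvalues}
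The next lemma proves Theorem~\ref{th:mourre}(ii).

\begin{lem}\label{lem:eigen}
If $O\in\Mc_p$ satisfies $\tau_t(O)=e^{iEt}O$ for all $t$, then $O$ is a multiple of the identity. Consequently, the only eigenvectors of $L$ are the multiples of $\Ob$, and $L(p)$ has none if $p\notin2\pi\Z^3$.
\end{lem}

\begin{proof}
Fix any cap $\Sigma$, and let $\hat\Omega$ be the lift of $\Ob$ at momentum $0$. By~\eqref{eq:rep}, the vector $O\Ob$ is zero or an eigenvector of $L(p)$. Its lift at momentum $p$ is $O\hat\Omega$. We apply Lemma~\ref{lem:thomson}(a) to constant sequences, with test vectors in a dense subset of $\hat\Hc$. With $K_u=\int u^2K(t)dt$ and $\tilde K_u=\int\tilde u^2\tilde K(t)dt$, it gives
\[K_u\hat\Omega=\tilde K_u\hat\Omega,\qquad K_uO\hat\Omega=\tilde K_uO\hat\Omega.\]
As $\tilde K_u$ commutes with $O$, we deduce $[K_u,O]U_y\Ob=0$ for all $y$. The vectors $B'U_y\Ob$ with $B'\in\Wc'$ are total, since $\Ob$ is cyclic for $\Mc_0'$. Hence $[K_u,O]=0$. Letting $u^2$ tend to a Dirac mass and conjugating by translations, we find that $O$ commutes with $K_z=U_zKU_z^*$ for all $z$.

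The product $K_zK_{z+2e}$ is a non-zero multiple of $|z\rangle\langle z+2e|$ tensored with a unitary. So $O$ commutes with each projection $\one_{X=z}$, then with each $S_b$, and thus with $V$. It follows that $O=\bigoplus_zO_z$ with $O_z\in\Wc$, and that $e^{it\Hf}O_ze^{-it\Hf}=e^{iEt}O_z$. Then $O_z\Omega$ is a multiple of $\Omega$, the only eigenvector of $\Hf$. As $\Omega$ is separating, $O_z$ is a scalar. Commutation with the $S_b$ shows that it does not depend on $z$.

Now let $B\in\Mc_p$, and let $O$ be a weak limit point of $T^{-1}\int_0^Te^{-iEt}\tau_t(B)dt$ as $T\uparrow\infty$. By the above, $O$ is a scalar, and it vanishes if $p\notin2\pi\Z^3$. By the mean ergodic theorem, $\one_{\{E\}}(L(p))B\Ob=O\Ob$. The conclusion follows, because $\Mc_p\Ob=e^{ip\cdot X}\Mc_0\Ob$ is dense.
\end{proof}

\subsection{Compactness and Mourre estimate}

\begin{lem}\label{lem:compact}
Every sequence that is confined at momentum $0$ is relatively compact in $\Hc$.
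\end{lem}

\begin{proof}
We first show that the two copies of the particle stay close to each other, and then deal with the bosons.

\step1 Proof that $\sup_n\|\one_{|X|>R}\psi_n\|\to0$ as $R\uparrow\infty$.\\
Suppose not, and cover the sphere by finitely many caps of radius $\pi/4$. Along a subsequence, there are $r_n\to\infty$ and one such cap $\Sigma$ for which
\[\|\one_{-X\in\Lambda_n}\psi_n\|\ge c>0,\qquad\Lambda_n:=\{y:|y|\ge r_n,\ -y/|y|\in\Sigma\}.\]
Note that $\theta\cdot y\le0$ for $\theta\in\Sigma$ and $y\in\Lambda_n$. Since $K^2\ge(\sum_ec_e^4)\one_{X=0}$, the lifts satisfy
\[\|\one_{Y\in\Lambda_n}K\Psi_n\|\ge c'\|\one_{Y\in\Lambda_n}\one_{X=0}\Psi_n\|=c'\|\one_{-X\in\Lambda_n}\psi_n\|\ge cc'.\]
By~\eqref{eq:SNS}, $\|\Nc^{1/2}K\Psi_n\|\le C$. Let $\chi_n$ be the projection of $\one_{Y\in\Lambda_n}K\Psi_n$ onto the subspace where $\Nc\le R_0$ and where there are at most $R_n$ bosons. Choosing $R_0$ and then $R_n$ large enough, we have
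\[\langle\chi_n,K\Psi_n\rangle=\|\chi_n\|^2\ge c''>0,\]
and $\chi_n$ satisfies the assumptions of Lemma~\ref{lem:thomson}(b).

The functions $k_n(t)=\langle\chi_n,K(t)\Psi_n\rangle$ are uniformly bounded. They are also uniformly Lipschitz on $[-1,1]$. Indeed, by~\eqref{eq:weyl} and the second bound in~\eqref{eq:n}, the commutator $[\hat L,K]$ is $\Nc^{1/2}$-bounded and localized near $X=0$, so Lemma~\ref{lem:A}(iii) applies. We can thus choose $u$ real, with $\int u^2=1$ and $u^2$ so concentrated near $0$ that $\Re\int u^2k_n\ge c''/2$ for all $n$. This contradicts Lemma~\ref{lem:thomson}(b).

\step2 Conclusion.\\
Let $\Pi_R=\one_{|X|\le R}\,\Gamma(\one_{|s|\le2R})$. By~\eqref{eq:n}, we have $1-\Pi_R\le\one_{|X|>R}+e^{-\kappa R}\Nc$. Step~1 then gives $\sup_n\|(1-\Pi_R)\psi_n\|\to0$ as $R\uparrow\infty$. For every $T$,
\[\limsup_n\|\psi_n-e^{iTE_n}\Pi_Re^{-iTL}\Pi_R\psi_n\|\le2\sup_n\|(1-\Pi_R)\psi_n\|.\]
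So it suffices to show, for fixed $R$, that the distance from $\Pi_Re^{-iTL}\Pi_R$ to the compact operators tends to $0$ as $T\uparrow\infty$.

Expand $e^{-iTL}$ around $e^{-iTH}$ in powers of $\tilde V_0$. The term of order $m$ has norm at most $(T/4)^m/m!$. As $\exp(1)<4$, the terms with $m\ge T-4R$ have total norm $o(1)$.

Expand each remaining term in powers of $V$. The result is a norm-convergent series of time integrals. The matrix elements in $X$ of the integrands are finite linear combinations of operators
\[\Gamma\big(e^{-i\omega(T+\theta\cdot y)}\big)W(\zeta),\qquad|y|\le m<T-4R,\]
where $\zeta\in\hf$ depends continuously on the times. The shift by $T+\theta\cdot y$ moves the interval $[-2R,2R]$ off itself. Now, if $\pi,\pi'$ are orthogonal projections on $\hf$ with $\pi\pi'=0$, then
\[\Gamma(\pi')W(\zeta)\Gamma(\pi)=e^{-\|\zeta\|^2/2}\,\big|e^{ia^*(\pi'\zeta)}\Omega\big\rangle\big\langle e^{-ia^*(\pi\zeta)}\Omega\big|.\]
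After multiplication by $\Pi_R$ on both sides, the integrands therefore have finite rank and are continuous in norm. The remaining terms are thus compact.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mourre}]
Item~(ii) is Lemma~\ref{lem:eigen}. Item~(i) holds for every $A_\delta$ by Lemma~\ref{lem:A}, since $e^{|A_\delta|}\le\Nc$. We claim that~(iii) holds with $A=A_\delta$ and $\e=\delta$ for some $\delta$. Otherwise, there are $\delta_n\downarrow0$, $E_n\in\R$ and unit vectors $\psi_n$ with
\[\|(L-E_n)\psi_n\|+|\langle\Ob,\psi_n\rangle|\le\delta_n,\qquad\langle\psi_n,[L,iA_{\delta_n}]\psi_n\rangle\le\delta_n.\]
Lemma~\ref{lem:A}(ii) gives $\langle\psi_n,\Xi_{\delta_n}\psi_n\rangle\le C\delta_n$. Note that $\Xi_\delta\ge\frac12\min(1,\delta(N_++N_-))$. Hence $\psi_n'=\one_{N_++N_-\le1/\delta_n}\psi_n$ satisfies
\[\|\psi_n-\psi_n'\|^2\le C\delta_n,\qquad\|\Nc^{1/2}\psi_n'\|\le C.\]
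The sequence $(\psi'_n)$ is confined. By Lemma~\ref{lem:compact}, a subsequence converges to a unit vector $\psi\perp\Ob$. The line spanned by $\psi$ is invariant under $e^{-itL}$, so $\psi$ is an eigenvector. This contradicts Lemma~\ref{lem:eigen}.
\end{proof}

\section{Consequences of Mourre estimate}

\subsection{The diffusive resonance}
We turn the Mourre estimate into a spectral gap by complex deformation; see~\cite{EMR} for this general principle. As in~\cite{DFP,KS}, the diffusion constant is then read off from an isolated eigenvalue near $p=0$. Let $L_\alpha(p)=e^{\alpha A}L(p)e^{-\alpha A}$ be given by Theorem~\ref{th:mourre}(i). By analytic continuation from imaginary $\alpha$,
\begin{equation}\label{eq:deform}
\langle\varphi,e^{itL(p)}\psi\rangle=\langle e^{-\alpha A}\varphi,\,e^{itL_\alpha(p)}e^{\alpha A}\psi\rangle
\end{equation}
for $0<\alpha<\frac14$, $\varphi\in D(e^{-\alpha A})$ and $\psi\in D(e^{\alpha A})$.

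\begin{lem}\label{lem:res}
For $\alpha>0$ small enough, there are $c>0$, and a function $z(p)$ and rank-one projections $\Pi(p)$ that are analytic in a complex neighborhood of $p=0$, such that
\[\|e^{itL_\alpha(p)}-e^{itz(p)}\Pi(p)\|\le Ce^{-ct}\qquad\text{for all }t\ge0.\]
Moreover, $z(0)=0$ and $\Pi(0)=|e^{\alpha A}\Ob\rangle\langle e^{-\alpha A}\Ob|$.
\end{lem}

\begin{proof}
Write $L_\alpha=L_\alpha(0)$, and define $\Pi(0)$ as stated. By~\eqref{eq:deform}, it commutes with $e^{itL_\alpha}$, which acts as the identity on its range. In operator norm,
\[L_\alpha=L+i\alpha[L,iA]+O(\alpha^2).\]
Let $\Im z\le0$, and suppose that a unit vector $\psi\in D(L)\cap\ker\Pi(0)$ satisfies $\|(L_\alpha-z)\psi\|\le\e\alpha/2$. Then
\[\|(L-\Re z)\psi\|\le\|(L-z)\psi\|\le C\alpha,\qquad|\langle\Ob,\psi\rangle|\le\|(1-e^{-\alpha A})\Ob\|\le C\alpha.\]
For small $\alpha$, Theorem~\ref{th:mourre}(iii) applies and gives
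\[\Im\langle\psi,(L_\alpha-z)\psi\rangle\ge\e\alpha-C\alpha^2>\e\alpha/2,\]
which is a contradiction.

So, on $\ker\Pi(0)$, the operator $L_\alpha-z$ is bounded below by $\e\alpha/2$ throughout the half-plane $\Im z\le0$. It is invertible when $\Im z$ is very negative, hence on the whole half-plane. By Theorem~\ref{th:GP}, there is $t_0>0$ with $\|e^{it_0L_\alpha}-\Pi(0)\|\le\frac14$.

The bounded operator $e^{it_0L_\alpha(p)}$ is analytic in $p$. For small $p$, it therefore has a simple eigenvalue close to $1$, and the rest of its spectrum lies in the disk of radius $\frac13$. The associated projection $\Pi(p)$ commutes with the group, and the conclusion follows.
\end{proof}

\subsection{Proof of Corollary~\ref{cor:main}}
Fix $\alpha<\frac14$ as in Lemma~\ref{lem:res}. We split the proof into four steps.

\step1 Decay of correlations.\\
By~\eqref{eq:deform}, Lemma~\ref{lem:res} and density, $e^{itL}$ converges weakly to $|\Ob\rangle\langle\Ob|$. So $\tau_t(B)\Ob\rightharpoonup\langle\Ob,B\Ob\rangle\Ob$ for $B\in\Mc_0$. As $\Ob$ is cyclic for $\Mc_0'$, this proves~(i).

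Rotations and reflections of the lattice preserve $H$ and $\Ob$, so $\langle\Ob,v\Ob\rangle=0$. By~\eqref{eq:SNS}, $v\Ob\in D(\Nc^{1/2})$. Hence $\mathcal C(t)=\langle v\Ob,e^{-itL}v\Ob\rangle$ decays exponentially.

\step2 Variance of the position.\\
By~\eqref{eq:rep}, the characteristic function of $X(t)$ in the state $\Ob$ is
\[F_t(p)=\langle\Ob,e^{itL(p)}e^{ip\cdot X}\Ob\rangle.\]
The vector $e^{\alpha A}e^{ip\cdot X}\Ob$ is entire in $p$, by Lemma~\ref{lem:kms}, Theorem~\ref{th:mourre}(i) and the Cauchy--Schwarz inequality. Lemma~\ref{lem:res} thus gives
\[F_t(p)=Z(p)e^{itz(p)}+O(e^{-ct})\]
in a complex neighborhood of $0$, where $Z$ is analytic and $Z(0)=1$. By lattice symmetry, $X(t)$ has mean zero and scalar covariance. Differentiating at $p=0$, we deduce that, for some $D\ge0$,
\begin{equation}\label{eq:z}
z(p)=iD|p|^2+O(|p|^3),\qquad\|X(t)\Ob\|^2=6Dt+O(1).
\end{equation}
On the other hand, $X_1(t)-X_1=\int_0^t\tau_r(v)\,dr$, so
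\[\|(X_1(t)-X_1)\Ob\|^2=2t\int_0^\infty\Re\,\mathcal C+O(1).\]
This identifies $D$ with the Green--Kubo integral.

\step3 Proof that $D>0$.\\
If $D=0$, the variance in~\eqref{eq:z} is bounded. Then, for some small $p\ne0$, we have $\Re F_t(p)\ge\frac12$ for all $t\ge0$. By the mean ergodic theorem, $L(p)$ has a non-trivial kernel, which contradicts Theorem~\ref{th:mourre}(ii). This completes the proof of~(ii).

\step4 Brownian limit.\\
Let $O_\epsilon$ be the product in~(iii), and set $P_j=p_j+\dots+p_m$ and $t_0=0$. Repeated use of~\eqref{eq:rep} gives
\[O_\epsilon\Ob=\prod_{j=1}^m\Big(e^{i\epsilon^{-2}(t_j-t_{j-1})L(\epsilon P_j)}\,e^{i\epsilon p_j\cdot X}\Big)\Ob,\]
with the factors ordered from left to right. We conjugate by $e^{\alpha A}$. The factors $e^{i\epsilon p_j\cdot X}$ commute with $A$ and converge strongly to $1$. By Lemma~\ref{lem:res} and~\eqref{eq:z}, each deformed propagator with $t_j>t_{j-1}$ converges in norm to $e^{-D(t_j-t_{j-1})|P_j|^2}\Pi(0)$. Testing against the dense set $D(e^{-\alpha A})$, we obtain
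\[O_\epsilon\Ob\ \rightharpoonup\ \exp\Big(-D\sum_j(t_j-t_{j-1})|P_j|^2\Big)\Ob=\mathbb E\exp\Big(i\sum_jp_j\cdot\mathsf B_{t_j}\Big)\,\Ob.\]
Finally, $O_\epsilon B'U_y\Ob=e^{i\epsilon P_1\cdot y}B'U_yO_\epsilon\Ob$ for $B'\in\Wc'$. Since the vectors $B'U_y\Ob$ are total and $O_\epsilon$ is unitary, (iii) follows. The last assertion of the corollary is the case $m=1$, combined with L\'evy's continuity theorem.\qed

\appendix
\section{Standard tools}
We state the general results used above. The first one is Araki's perturbation theorem; see~\cite[Theorem~5.4.4 and Corollary~5.4.5]{BR} and~\cite[Section~5]{DJP}.

\begin{theor}\label{th:araki}
Let $\mathfrak M$ be a von Neumann algebra with a cyclic and separating unit vector $\Omega_0$, modular operator $e^{-\beta L_0}$ and modular conjugation $\mathcal J$. Let $V=V^*\in\mathfrak M$. Then $e^{-\beta(L_0+V)/2}\Omega_0$ is well defined, cyclic and separating, and it is annihilated by $L_0+V-\mathcal JV\mathcal J$. After normalization, it defines a $\beta$-KMS state for the dynamics generated by $L_0+V$. It is the sum of its Dyson series in $V$, whose $n$-th term has norm at most $(\beta\|V\|/2)^n/n!$.
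\end{theor}

The second one is the virial theorem; see~\cite{Mo} and~\cite[Proposition~7.2.10]{ABG}.

\begin{theor}
Let $L,A$ be self-adjoint, and assume that $r\mapsto e^{irA}Le^{-irA}-L$ is a $C^1$ family of bounded operators. Then $\langle\psi,[L,iA]\psi\rangle=0$ for every eigenvector $\psi$ of $L$.
\end{theor}

The last one is the Gearhart--Pr\"uss theorem; see~\cite[Theorem~V.1.11]{EN}.

\begin{theor}\label{th:GP}
Let $B$ generate a strongly continuous semigroup on a Hilbert space. If $(B-\mu)^{-1}$ exists and is uniformly bounded for $\Re\mu>0$, then $\|e^{tB}\|\le Ce^{-ct}$ for some $c>0$ and all $t\ge0$.
\end{theor}

\end{document}
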